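\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The Steklov spectrum of surfaces: sharp regularity]
{The Steklov spectrum of surfaces: the sharp regularity for hearing the boundary}
\author{Claude}
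\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Steklov spectrum determines the number and the lengths of the boundary components, in the class of compact surfaces with $C^{1,\alpha}$ boundary, if and only if $\alpha>1/2$. At the critical exponent we construct two Steklov isospectral bounded planar domains with different numbers of holes. The construction combines a local solution of the problem of prescribing the entire spectrum with Diophantine approximation.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Steklov spectrum}
By a \emph{surface with $C^{1,\alpha}$ boundary} we mean a relatively compact domain $\Omega$ in a smooth Riemannian surface whose boundary is non-empty and of class $C^{1,\alpha}$. The Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ of $\Omega$ are the numbers $\sigma$ for which the problem
\[
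\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega
\]
has a non-zero solution. They form the spectrum of the Dirichlet-to-Neumann operator in $L^2(\partial\Omega)$, whose quadratic form is the Dirichlet integral of the harmonic extension. We write $\ell_1,\dots,\ell_k$ for the lengths of the components of $\partial\Omega$.

\subsection{Spectral asymptotics}
Girouard, Parnovski, Polterovich and Sher \cite{GPPS}, extending \cite{Ro,Ed}, showed that for a smooth boundary $\sigma_j$ differs by $O(j^{-\infty})$ from the $j$-th eigenvalue of a union of disks of perimeters $\ell_1,\dots,\ell_k$. For finitely smooth boundaries, Causley \cite{Ca} obtained remainders whose decay depends on the smoothness. The difference is $O(1)$ for $C^{1,1}$ boundaries \cite{GKLP}, and $o(j)$ for $C^1$ and Lipschitz boundaries \cite{Ag,KLP}. The last two estimates detect only the total length. Our first result shows that the individual lengths remain visible well below $C^{1,1}$.

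\begin{theorem}\label{thm:trace}
Let $\Omega$ be a surface with $C^{1,\alpha}$ boundary, $\alpha>1/2$. Then for every $\tau\in\R$,
\[
\lim_{\lambda\to\infty}\frac{\pi}{\lambda}\sum_{\sigma_j\le\lambda}e^{i\tau\sigma_j}=\sum_{r:\ \tau\in\ell_r\Z}\ell_r .
\]
\end{theorem}

For $\alpha=1/2$, in contrast, all the eigenvalues can be prescribed within an open set of sequences. Given a sequence $t$ and a finite interval $I\subset\Z$, let $\|t\|_{\A(I)}$ be the infimum of $\sum|a_\nu|$ over all representations $t_n=\sum_\nu a_\nu e^{inx_\nu}$, $n\in I$, with real $x_\nu$. We define three Banach spaces of sequences indexed by $n\ge1$ by the norms
\begin{gather*}
\|t\|_{\W}=\sup_{\lambda=1,2,4,\dots}\|t\|_{\A([\lambda,4\lambda])},\qquad
\|t\|_{\W_0}=\|t\|_\W+\sup_m\Big|\sum_{n\le m}\frac{t_n}{n}\Big|,\\
\|y\|_{\V}=\|(y_{2n}-y_{2n-1})\|_{\W}+\|(y_{2n}+y_{2n-1})\|_{\W_0}.
\end{gather*}
There are continuous inclusions $\ell^2\subset\V\subset\ell^\infty$, and $\V$ contains every periodic sequence of mean zero.

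\begin{theorem}\label{thm:flex}
There is $\gamma_*\in(0,1/4)$ with the following property. For each $\gamma\in(0,\gamma_*)$ there is a strictly increasing positive sequence $G^\gamma$, with
\[
G^\gamma_{2n-1}=n-\gamma,\qquad G^\gamma_{2n}=n+\gamma\qquad\text{for all large }n,
\]
such that for every sufficiently small real $y\in\V$ the sequence $G^\gamma+y$ is the non-zero Steklov spectrum of a simply connected planar domain with $C^{1,1/2}$ boundary of length $2\pi$.
\end{theorem}

\subsection{Spectral invariants}
The main theorem of \cite{GPPS} states that the multiset $\{\ell_1,\dots,\ell_k\}$ is a spectral invariant of a smooth surface. Its authors asked for an extension to non-smooth boundaries. Our main result settles this problem in the H\"older scale.

\begin{theorem}\label{thm:main}
\textup{(i)} If $\alpha>1/2$, any two Steklov isospectral surfaces with $C^{1,\alpha}$ boundaries have the same number of boundary components, with the same lengths.

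\textup{(ii)} There exist two bounded connected planar domains with $C^{1,1/2}$ boundaries which have the same Steklov spectrum, including multiplicities, and different numbers of boundary components.
\end{theorem}

In particular, the theorem of \cite{GPPS} fails for $C^1$ and for Lipschitz planar domains.

\subsection{Discussion}
Part (i), together with the equality case of Weinstock's inequality $\sigma_1\ell_1\le2\pi$ for simply connected domains \cite{We}, gives the following.

\begin{corollary}
The disk is determined by its Steklov spectrum among all bounded planar domains with $C^{1,\alpha}$ boundary, $\alpha>1/2$.
\end{corollary}

Non-congruent Steklov isospectral planar domains were recently found by Hu, Shi and Tang \cite{HST}; their domains are convex and analytic. For orbifolds the boundary lengths need not be determined, although the topology of the boundary is \cite{Orb}. For direct and inverse results on curvilinear polygons, see \cite{LPPS,KLPPS}.

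Several ideas below are borrowed. The symplectic structure in Lemma \ref{lem:sympl} is that of Nag and Sullivan \cite{NS}. Our boundaries are built from series with quadratic phases, studied by Hardy and Littlewood \cite{HL}. Step 3 in the proof of Lemma \ref{lem:F} is a discrete form of the paracontrolled ansatz of \cite{GIP}. The extra condition defining $\W_0$ reflects the product inequalities of \cite{HPS} and the determinant formula of \cite{EW}. Theorem \ref{thm:flex} may be compared with the description of the spectra of Hill operators in \cite{MO}. The use of topological stability to prescribe finitely many eigenvalues goes back to Colin de Verdi\`ere \cite{CdV}; see \cite{Ja} for the Steklov problem.

Our examples have many holes, and the method does not answer the following.

\begin{question}
Can a simply connected planar domain with $C^1$ boundary be Steklov isospectral to a multiply connected one?
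\end{question}

\section{Proofs}
From now on $\lambda$ and $\mu$ range over $1,2,4,\dots$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constant factors, and $\HS$ denotes the Hilbert--Schmidt norm.

\subsection{The Dirichlet-to-Neumann operator in arclength}
Let $\varphi$ be an increasing $C^{1,\alpha}$ diffeomorphism of $\T=\R/2\pi\Z$. Let $\D_\varphi$ be the operator in $L^2(\T,ds)$ whose form at $f$ is the Dirichlet integral of the harmonic extension of $f\circ\varphi^{-1}$ to the unit disk. This is the Dirichlet-to-Neumann operator of a simply connected domain of perimeter $2\pi$, if $s$ is arclength and $e^{i\varphi(s)}$ is the boundary value of a Riemann map.

We work on functions of mean zero, with the basis $e_m=e^{ims}/\sqrt{2\pi}$, $m\ne0$. Put $Ne_m=|m|e_m$, $Je_m=\operatorname{sgn}(m)e_m$, and
\[
L(s,s')=\log\frac{\sin\frac12(\varphi(s)-\varphi(s'))}{\sin\frac12(s-s')}=\sum_{m,m'}\widehat L(m,m')e^{ims+im's'} .
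\]

\begin{lemma}\label{lem:sympl}
We have $\D_\varphi=N^{1/2}\big(Q+\sqrt{1+Q^2}\big)N^{1/2}$, where $Q$ is bounded and self-adjoint, $QJ=-JQ$, and
\begin{equation}\label{eq:Q}
\langle Qe_{\mp m'},e_{\pm m}\rangle=2\sqrt{mm'}\,\widehat L(\pm m,\pm m'),\qquad m,m'\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Define $C$ by $CN^{1/2}f=N^{1/2}(f\circ\varphi^{-1})$. It is bounded and invertible, and $\D_\varphi=N^{1/2}AN^{1/2}$ with $A=C^*C$. Since $\int\bar f\,df$ is invariant under reparametrisation, $C^*JC=J$. Hence $CJC^*=J$ and $JAJ=A^{-1}$. Take $Q=(A-A^{-1})/2=(A-JAJ)/2$. Formula \eqref{eq:Q} follows from
\[
\langle\D_\varphi f,g\rangle=-\frac1\pi\iint\log\big|2\sin\tfrac12(\varphi(s)-\varphi(s'))\big|\,f'(s')\overline{g'(s)}\,ds\,ds' .\qedhere
\]
\end{proof}

We shall repeatedly use the inclusion $C^{1/2}\subset H^{3/8}$ on curves together with the next lemma.

\begin{lemma}\label{lem:compare}
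Let $\D,\D'$ be non-negative self-adjoint operators on a finite union of closed curves, with form domain $H^{1/2}$. If $|\langle(\D-\D')f,f\rangle|\le\eta\|f\|^2_{H^{-3/8}}$, then
\[
|\sigma_j(\D)-\sigma_j(\D')|\lesssim\eta\,(1+\sigma_j(\D))^{-3/4},
\]
uniformly for bounded $\eta$.
\end{lemma}

\begin{proof}
By the L\"owner--Heinz inequality, $\|f\|^2_{H^{-3/8}}\le C\langle(1+\D)^{-3/4}f,f\rangle$. Thus for $a\ge1$ the operator $\D'$ lies between $\D\pm C\eta(1+\D/a)^{-3/4}$. For $a>C\eta$ both are increasing functions of $\D$, and the min-max principle applies.
\end{proof}

\subsection{Proof of Theorems \ref{thm:trace} and \ref{thm:main}(i)}
We may assume $\alpha<1$. First consider $\D_\varphi$. For $0<|h|\le\pi$ let
\[
g_h(s)=(\partial_sL)(s,s-h)=\tfrac12\varphi'(s)\cot\tfrac12(\varphi(s)-\varphi(s-h))-\tfrac12\cot\tfrac h2 .
\]
Then $\|g_h\|_\infty\lesssim|h|^{\alpha-1}$ and $\|g_h\|_{C^\alpha}\lesssim|h|^{-1}$. Since $L$ is symmetric, the entry \eqref{eq:Q} is $O(v_{m+m'})$, where $v_k=\int|\widehat{g_h}(k)|\,dh$. By Minkowski's inequality,
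\[
\Big(\sum_{\lambda\le k<2\lambda}v_k^2\Big)^{1/2}\lesssim\int_0^\pi\min(h^\alpha,\lambda^{-\alpha})\frac{dh}h\lesssim\lambda^{-\alpha}\log2\lambda .
\]
Let $\Lambda_n=N(1+|N-n|)^{-1}$, $a_n=\|\Lambda_n^{1/2}Q\Lambda_n^{1/2}\|_{\HS}$ and $b_n=\|Q\Lambda_n^{1/2}\|_{\HS}$. We sum first over $n$ and $m+m'=k$, treating $k\le\lambda/2$, $k\ge10\lambda$ and the remaining $k$ separately. This gives
\[
\sum_{\lambda\le n<2\lambda}(a_n^2+b_n^2)\lesssim(\log2\lambda)^2\sum_kk\min(k,\lambda)v_k^2\lesssim\lambda^{2-2\alpha}(\log2\lambda)^4=o(\lambda).
\]
Hence $\eta_n=a_n+b_n^2$ tends to zero along a set of density one. Since $0\le\sqrt{1+Q^2}-1\le Q^2$, the operator $\D_\varphi$ lies between $N\pm\eta_n(1+|N-n|)$. For $\eta_n<1$ these are increasing functions of $N$, so $\sigma_{2n-1}$ and $\sigma_{2n}$ are within $\eta_n$ of $n$. By monotonicity, $\sigma_j\sim j/2$ along all $j$. The formula of Theorem \ref{thm:trace} follows for $\D_\varphi$, and by scaling for any perimeter.

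For general $\Omega$, map a collar of each boundary curve conformally onto a round annulus. By the Kellogg--Warschawski theorem \cite[Theorem 3.6]{Po}, the boundary correspondences are $C^{1,\alpha}$ diffeomorphisms. In the new coordinates, the Dirichlet forms of $\Omega$ and of a union of $k$ disks differ by a form with a smooth kernel, because the two surfaces agree near the boundary \cite{LU}. Returning to arclength multiplies the kernel by $C^\alpha$ Jacobians, so Lemma \ref{lem:compare} applies. Thus the spectrum of $\Omega$ differs by $o(1)$ from that of a direct sum of rescaled operators $\D_\varphi$. This proves Theorem \ref{thm:trace}.

The least $\tau>0$ at which the limit is non-zero is the shortest boundary length. The value of the limit there gives its multiplicity. Subtracting the contribution of these components and repeating, we obtain Theorem \ref{thm:main}(i). \qed

\subsection{Boundaries with quadratic phases}
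The definition of $\A(I)$ makes sense for coefficients $a_\nu$ in a normed space, in particular for operators. The norm is submultiplicative and dominates the supremum norm. For scalar sequences, the discrete Fourier transform and Bernstein's theorem give
\begin{equation}\label{eq:A}
\|t\|_{\A(I)}\le\|t\|_{\ell^2(I)},\qquad \|(f(n/\lambda))\|_{\A(I)}\lesssim\|f\|_{C^{3/4}}\quad(|I|\lesssim\lambda).
\end{equation}
A partition of unity shows that $\|t\|_\W$ controls $\|t\|_{\A([\lambda,C\lambda])}$ for each fixed $C$.

Fix $\theta=\sqrt2$. If $d$ runs over an interval $I\subset\Z$, the points $\theta d$ are $\gtrsim1/|I|$ apart modulo $1$. The large sieve inequality \cite{MV} says that if the $x_q$ are $\delta$-separated modulo $1$, then the matrix $(e^{2\pi ipx_q})_{p\in I,\,q}$ has norm at most $(|I|+1/\delta)^{1/2}$. Thus
\begin{equation}\label{eq:sieve}
\big\|(e^{2\pi i\theta pq})_{p\in I,\,q\in I'}\big\|\lesssim(|I|+|I'|)^{1/2}.
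\end{equation}

For a complex sequence $t\in\W$ of small norm $\eps$, put
\begin{equation}\label{eq:w}
w(s)=2\sum_{k\ge1}\frac{t_k}{k}\cos(ks+\pi\theta k^2),\qquad \varphi(s)=2\pi\int_0^se^w\Big/\int_0^{2\pi}e^w .
\end{equation}
For a smooth compactly supported $\chi$, squaring and summing by parts gives
\[
\Big|\sum_k\chi(k/\lambda)e^{iks\pm\pi i\theta k^2}\Big|^2\lesssim\sum_{|d|\lesssim\lambda}\lambda\big(1+\lambda\dist(\theta d,\Z)\big)^{-2}\lesssim\lambda .
\]
Expanding $t$ into exponentials, we see that the dyadic pieces of $w$ are $O(\eps\lambda^{-1/2})$. Hence $\|w\|_{C^{1/2}}\lesssim\eps$.

For complex $t$ we define $L$ and $Q$ by the same formulas as before. Write $L=L_1+L_2$ and $Q=Q_1+Q_2$, where $L_1,Q_1$ are the terms linear in $t$. If $W'=w$, then $L_1=\frac12(W(s)-W(s'))\cot\frac12(s-s')$, whence
\begin{equation}\label{eq:L1}
\widehat L_1(\pm m,\pm m')=\frac{\widehat w(\pm k)}k=\frac{t_k}{k^2}e^{\pm\pi i\theta k^2},\qquad m,m'\ge1,\quad k=m+m'.
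\end{equation}

\begin{lemma}\label{lem:Q}
Let $a,b<1$. Then $\|N^aQN^b\|\lesssim\eps$ if $a+b\le1/2$, and $\|N^aQ_2N^b\|\lesssim\eps$ if $a+b\le1$. Moreover, for every $\lambda$ there is a function $\Lambda$ on $\T^2$ such that
\[
|\Lambda(s,s')|\lesssim\frac{\eps\lambda}{(1+\lambda|s-s'|)^2},\qquad \widehat\Lambda(m,m')=\lambda^2\widehat L_2(m,m')\quad\text{for }\tfrac\lambda2\le|m|,|m'|\le5\lambda .
\]
\end{lemma}

\begin{proof}
Let $\delta,\delta'$ be the symmetric second differences in $s,s'$ with small steps $\tau\le\tau'$, and let $h=|s-s'|\le\pi$. We claim that
\begin{equation}\label{eq:diff}
|\delta L_2|\lesssim\eps^2\tau^{3/2}(h+\tau)^{-1/2},\qquad |\delta\delta'L_2|\lesssim\eps^2(\tau\tau')^{3/2}h^{-2}\quad\text{if }h\ge4\tau'.
\end{equation}
Up to a constant, $L=\Phi(w)+S(\varphi(s)-\varphi(s'))-S(s-s')$. Here $\Phi(w)$ is the logarithm of the mean of $e^w$ between $s$ and $s'$, and $S(x)=\log(2\sin(x/2)/x)$.

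The terms containing $S$ have a $C^{1/2}$ derivative in $s$. Their mixed derivative is a sum of expressions $f(s)f(s')g(s,s')$, with $f\in C^{1/2}$ and $g$ Lipschitz. Their differences are therefore $O(\tau^{3/2})$ and $O((\tau\tau')^{3/2})$. The same is true of $\Phi(w)$ when $h\asymp1$, and $\Phi(w)$ is bounded for all $h$. All these quantities are holomorphic in $w$ in a fixed ball of $C^{1/2}$. By the Schwarz lemma, removing the linear term gains a factor $\|w\|_{C^{1/2}}^2$.

The non-linear part of $\Phi$ does not change when a constant is added to $w$. So we may rescale an interval of length $r\asymp h+\tau$ to unit length and assume that the norm of $w$ on it is $O(\eps r^{1/2})$. The resulting bounds $\eps^2r(\tau/r)^{3/2}$ and $\eps^2r(\tau\tau'/r^2)^{3/2}$ prove \eqref{eq:diff}.

Let $P_\lambda$ be the projection onto $\lambda\le|m|<2\lambda$. For $\mu\le\lambda$ take $\tau=1/(10\lambda)$ and $\tau'=1/(10\mu)$. The symbols of $\delta,\delta'$ are then bounded away from zero on the ranges of $P_\lambda,P_\mu$. By \eqref{eq:diff} and Schur's test, the operator with kernel $\delta\delta'L_2$ has norm $O(\eps^2\tau^{3/2}\tau'^{1/2})$. Thus
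\[
\|P_\lambda Q_2P_\mu\|\lesssim\eps^2\lambda^{-1},\qquad\text{while}\qquad \|P_\lambda Q_1P_\mu\|\lesssim\eps\mu^{1/2}\lambda^{-1}
\]
by \eqref{eq:L1} and \eqref{eq:sieve}. The transposes satisfy the same bounds, and summing over dyadic blocks gives the norm estimates. Finally, take $\tau=\tau'=1/(10\lambda)$. We obtain $\Lambda$ by applying to $\lambda^2\delta\delta'L_2$, in each variable, a smooth multiplier at scale $\lambda$ which inverts the symbol of $\delta$ for $\lambda/2\le|m|\le5\lambda$.
\end{proof}

\subsection{Reduction to matrices of order two}
Put $Z=Q(1+\sqrt{1+Q^2})^{-1}$, an odd power series in $Q$ beginning with $Q/2$. For real $t$, Lemma \ref{lem:sympl} reads
\[
\D_\varphi=N^{1/2}(1+Z)(1-Z)^{-1}N^{1/2}.
\]
With $g=(1-Z)^{-1}N^{1/2}f$, the equation $\D_\varphi f=\sigma f$ becomes
\begin{equation}\label{eq:eig}
\frac{\sigma-N}{\sigma+N}\,g=Zg .
\end{equation}
Let $\sigma=n+z$, where $n\ge1$ and $|z|\le3/4$. Let $\rho$ be the multiplier equal to $0$ on $e_{\pm n}$ and to $(\sigma+N)/(\sigma-N)$ on the other modes. Denote by $F_n(z)$ the matrix of the compression of $2nZ(1-\rho Z)^{-1}$ to the span of $e_{\pm n}$, in the basis $e^{\pm2\pi i\theta n^2}e_{\pm n}$.

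\begin{lemma}\label{lem:F}
If $\eps$ is small enough, then $1-\rho Z$ is invertible for all $n$ and $z$. The entries of $(F_n(z))_{n\ge1}$ are holomorphic functions of $(t,z)$ with values in $\W$, of norm $O(\eps)$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and let $n\in I=[\lambda,4\lambda]$. It suffices to prove invertibility and a uniform bound in $\A(I)$. Indeed, each $F_n$ is then holomorphic, and a bounded map into $\W$ with holomorphic coordinates is holomorphic.

\smallskip
\emph{Step 1: eliminating the far modes.} Call the modes $\pm(n+p)$ with $|p|\le\lambda/2$ \emph{near}, and let $\Pi$ be the projection onto them. Put $\rho'=\Pi\rho$ and $\rho''=\rho-\rho'$, so that $\|\rho''\|\lesssim1$. Then
\begin{equation}\label{eq:far}
Z^\flat:=\Pi Z(1-\rho''Z)^{-1}\Pi=\Pi\big(\tfrac12Q_1+\tfrac12Q_2+\tfrac14Q_1\rho''Q_1\big)\Pi+O(\eps\lambda^{-3/2})
\end{equation}
in operator norm. To see this, expand in powers of $Q$. By Lemma \ref{lem:Q}, the operators $\Pi QN^{-1/4}$, $\Pi Q_2N^{1/4}$ and their transposes are $O(\eps\lambda^{-3/4})$, and $N^{1/4}QN^{1/4}=O(\eps)$. So a product with $r\ge3$ factors $Q$ is $O((C\eps)^r\lambda^{-3/2})$. A product with two factors, one of them $Q_2$, is $O(\eps^2\lambda^{-3/2})$.

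Set $M=\lambda^2N^{-1/2}Z^\flat N^{-1/2}$ and $R=\lambda^{-2}N\rho'$. The multiplier $\lambda^{-2}N\rho$ acts on the modes $\pm(n+l)$ by
\[
R_l=\frac{(n+l)_+(2n+l+z)}{\lambda^2(z-l)}\quad(l\ne0),\qquad R_0=0 .
\]
Let $\Delta_0$ be the projection onto $p=0$, and let $\Delta_a$, $a\ge1$, be the projection onto the near modes with $2^{a-1}\le|p|<2^a$. We have $1-\rho Z=(1-\rho'Z(1-\rho''Z)^{-1})(1-\rho''Z)$. So it is enough to invert $1-RM$, and then
\[
F_n(z)=2(n/\lambda)^2\,\Delta_0M(1-RM)^{-1}\Delta_0 .
\]

We identify the spaces of near modes for all $n\in I$ by means of the bases $\omega_p^{\pm1}e_{\pm(n+p)}$, where $\omega_p=e^{\pi i\theta(2n^2+4np+p^2)}$. The reason for this choice is the identity
\[
e^{\pi i\theta(2n+p+q)^2}=\omega_p\,\omega_q\,e^{2\pi i\theta pq}.
\]
Let $X_s$ be this space with the norm $\|f\|_s=\sup_a2^{sa}\|\Delta_af\|$. We call an operator depending on $n$ $O_\A(\eta)$ if its operator-valued $\A(I)$ norm is $O(\eta)$. The underlying norm is that of $\ell^2$ unless stated otherwise.

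\smallskip
\emph{Step 2: the structure of $M$.} We claim that $M=H+G+E$, where:
\begin{itemize}
\item[(a)] $H$ interchanges positive and negative modes, and its two blocks have entries $h^\pm_{2n+p+q}e^{\pm2\pi i\theta pq}$ with $\|h^\pm\|_{\A([\lambda,9\lambda])}\lesssim\eps$;
\item[(b)] $G=O_\A(\eps)$;
\item[(c)] $\|E\|\lesssim\eps$ and $|\langle Ef,g\rangle|\lesssim\eps\lambda^{-1/2}\|f\|_{1/2}\|g\|_{1/2}$ for each $n$.
\end{itemize}
The remainder in \eqref{eq:far} contributes to $E$. By \eqref{eq:L1}, the term $Q_1/2$ contributes to $H$, with the sequence $h_k=(\lambda/k)^2t_k$.

The term $Q_1\rho''Q_1/4$ gives $G$. Its blocks have entries
\[
\sum_{|l|>\lambda/2}h_{2n+p+l}\,e^{\pm2\pi i\theta pl}\,R_l\,e^{\mp2\pi i\theta lq}\,h_{2n+l+q}.
\]
Consider the part with $|l|\asymp\mu\gtrsim\lambda$. On the indices for which $R_l\ne0$, the sequence $h$ is a sum of exponentials whose coefficients have total size $O(\eps\lambda^2/\mu^2)$. The diagonal operator $(R_l)$ is $O_\A(\mu/\lambda^2)$, as one sees by expanding $(n+l)_+$ into exponentials of $n+l$ using \eqref{eq:A}. By \eqref{eq:sieve} this part is $O_\A(\eps^2\lambda^2/\mu^2)$. Summing over $\mu$ gives (b).

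It remains to treat $Q_2/2$. We consider one block, the other being symmetric. With $\Lambda_x(s)=\Lambda(s+x/2,s-x/2)$, its entries in the original basis are
\[
\widehat\Lambda(n+p,n+q)=\frac1{2\pi}\int_{-\pi}^\pi\widehat{\Lambda_x}(2n+p+q)\,e^{-i(p-q)x/2}\,dx .
\]
Replace the last exponential by $1$. We obtain $r_{2n+p+q}$, where the $r_k$ are the Fourier coefficients of a function bounded by $O(\eps)$. By \eqref{eq:A}, this contributes to $H$, with the sequence $r_ke^{-\pi i\theta k^2}$. The Hankel matrix $(\widehat{\Lambda_x}(2n+p+q))$ has norm at most $\|\Lambda_x\|_\infty$, and the exponential conjugates it by a diagonal unitary matrix. Hence the error $E'$ of the replacement satisfies $\|E'\|\lesssim\eps$ and
\[
\|\Delta_aE'\Delta_b\|\lesssim\int\|\Lambda_x\|_\infty\min(1,2^{\max(a,b)}|x|)\,dx\lesssim\eps\big(2^{\max(a,b)}/\lambda\big)^{3/4}.
\]
Multiplying by $2^{-(a+b)/2}$ and summing over $2^a,2^b\lesssim\lambda$ gives (c).

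\smallskip
\emph{Step 3: inversion without $E$.} Let $M_0=H+G$. By \eqref{eq:sieve},
\[
\Delta_aH\Delta_b=O_\A(\eps2^{\max(a,b)/2}),\qquad \Delta_aR=O_\A(2^{-a}).
\]
Put $H'=\sum_{a>b}\Delta_aH\Delta_b$, $H''=H-H'$ and $P=H''RH'$. We claim that
\begin{equation}\label{eq:peak}
\Delta_aP\Delta_b=O_\A\big(\eps^2(1+\max(a,b))\big).
\end{equation}
In this product the intermediate index runs over $l_0\le|l|\le\lambda/2$, where $l_0\asymp2^{\max(a,b)}$. Expand $h^\pm$ into exponentials, and write $R_l$ as a quadratic polynomial in $n/\lambda$. Each of its three coefficients $c_l$ satisfies $c_l=\mathrm{const}/l+O(l^{-2}+\lambda^{-1})$ and $c_{l+1}-c_l=O(l^{-2})$. We are left with matrices independent of $n$, whose entries have modulus
\[
\Big|\sum_{l_0\le|l|\le\lambda/2}c_l\,e^{\pm2\pi il(\theta(p-q)+x)}\Big|\lesssim\min\Big(1,\frac1{l_0\dist(\theta(p-q)+x,\Z)}\Big)
\]
for some $x\in\R$. The first bound holds because the partial sums of $\sum\sin(ly)/l$ are uniformly bounded. The second follows by summation by parts. Since $|p-q|\lesssim l_0$, the row and column sums are $O(\log2l_0)$. This proves \eqref{eq:peak}.

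Summing over blocks, we find that each of the operators
\[
RH':X_{1/2}\to X_{1/2},\qquad H'':X_{3/4}\to X_{-1/4},\qquad P+G:X_{1/2}\to X_{-1/4}
\]
is $O_\A(\eps)$, and that $R:X_{-1/4}\to X_{3/4}$ is $O_\A(1)$. The substitution $\psi=(1-RH')^{-1}\chi$ turns the equation $\psi=e+RM_0\psi$ into
\[
\chi=e+R\big(H''+(P+G)(1-RH')^{-1}\big)\chi .
\]
For small $\eps$ this is solved by a Neumann series in $X_{3/4}$. Therefore $(1-RM_0)^{-1}:X_{3/4}\to X_{1/2}$ is $O_\A(1)$. Since $\Delta_0H'=0$, we have $\Delta_0M_0\psi=\Delta_0(H''\chi+(P+G)\psi)$. It follows that $\Delta_0M_0(1-RM_0)^{-1}\Delta_0=O_\A(\eps)$.

\smallskip
\emph{Step 4: restoring $E$.} For each fixed $n$, Step 3 applies with $G+E$ in place of $G$. It also applies to the transposed matrices. Thus $1-RM$ is invertible, and by (c),
\[
\Delta_0\big(M(1-RM)^{-1}-M_0(1-RM_0)^{-1}\big)\Delta_0=\Delta_0(1-M_0R)^{-1}E(1-RM)^{-1}\Delta_0
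\]
is $O(\eps\lambda^{-1/2})$ for each $n$. By \eqref{eq:A}, its four entries have norm $O(\eps)$ in $\A(I)$.
\end{proof}

\subsection{The spectral map}
Define
\[
(\K y)_n=\sum_{k>n,\ k\ne2n}\frac{2n^2(k-n)}{k^3(2n-k)}\,y_k .
\]
We take $t=\kappa u$, where $\kappa\in\mathbb C$ is small and $u\in\W$ is close to the constant sequence $\mathbf 1$.

\begin{lemma}\label{lem:map}
There are holomorphic $\W$-valued functions $\zeta^\pm(\kappa,u)$, defined near $(0,\mathbf 1)$, with the following properties. For $\kappa>0$ and real $u$, the eigenvalues $\sigma_{2n-1}<\sigma_{2n}$ of $\D_\varphi$ are
\[
\sigma_n^\mp=n\,\frac{2n+\zeta_n^\mp}{2n-\zeta_n^\mp}.
\]
The map
\[
\Psi(\kappa,u)=\Big(\frac{\zeta^+-\zeta^-}{\kappa},\ \frac{\zeta^++\zeta^-}{2\kappa^2}\Big)
\]
is holomorphic with values in $\W\times\W_0$, and $\Psi(0,u)=\big((u_{2n}),\K(u^2)\big)$.
\end{lemma}

\begin{proof}
For real $t$, \eqref{eq:eig} shows that $n+z$ is an eigenvalue of $\D_\varphi$ exactly when $\zeta=2nz/(2n+z)$ is an eigenvalue of $F_n(z)$, and that the geometric multiplicities agree. In terms of the entries of $F=F_n(z)$, this condition is
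\begin{equation}\label{eq:zeta}
\zeta=\tfrac12(F_{11}+F_{22})\pm\big(F_{12}F_{21}+\tfrac14(F_{11}-F_{22})^2\big)^{1/2}.
\end{equation}
By \eqref{eq:L1}, the part of $F$ linear in $t$ is $\frac12t_{2n}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The quadratic part of either diagonal entry at $z=0$ is
\[
2n\sum_{m\ge1,\ m\ne n}\frac{nm\,t_{n+m}^2}{(n+m)^4}\cdot\frac{n+m}{n-m}=\K(t^2)_n .
\]
Divide \eqref{eq:zeta} by $\kappa$ and regard it as an equation for $\zeta/\kappa$ in the Banach algebra $\W$. By Lemma \ref{lem:F} and the implicit function theorem, it has holomorphic solutions $\zeta^\pm=\pm\frac12\kappa(u_{2n})+O(\kappa^2)$. The square root has $z$-derivative $O(\kappa^2)$, so
\[
\bar\zeta:=\tfrac12(\zeta^++\zeta^-)=\kappa^2\K(u^2)+O(\kappa^3)\quad\text{in }\W .
\]
By Rouch\'e's theorem, $\det(\zeta-F_n(z))$ has exactly two zeros in $|z|<3/4$. For small real $t$ we also have $\sigma_1>1/2$. Hence for $\kappa>0$ and real $u$ we have found all the non-zero eigenvalues, and they are simple.

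It remains to show that $\sum_{n\le\nu}\bar\zeta_n/n=O(\kappa^2)$ uniformly in $\nu\ge1$. Put $T=(N-\nu)/(N+\nu)$. We claim that
\begin{equation}\label{eq:det}
\sum_{n,\pm}\log\frac{1+\nu/\sigma_n^\pm}{1+\nu/n}=\frac12\sum_{m,m'}Z_{mm'}Z_{m'm}(1-T_mT_{m'})+\sum_{r\ge2}\frac{\operatorname{Tr}\big(Z^{2r}-(TZ)^{2r}\big)}{2r}.
\end{equation}
By Lemma \ref{lem:Q}, the operator $N^{3/4}ZN^{-1/4}$, its transpose and $N^{1/4}ZN^{1/4}$ are $O(\kappa)$. So $Z$ has norm $O(\kappa)$ in the Schatten class $S_4$, and the last sum is $O(\kappa^4)$. Also, for $\mu\le\lambda$, the blocks $P_\lambda ZP_\mu$ and $P_\mu ZP_\lambda$ have squared Hilbert--Schmidt norm $O(\kappa^2(\mu/\lambda)^{3/2})$. On these blocks $0\le1-T_mT_{m'}\lesssim\min(\lambda/\nu,1,\nu/\mu)$. Thus the right side of \eqref{eq:det} converges absolutely and is $O(\kappa^2)$, uniformly in $\nu$.

To prove \eqref{eq:det}, take real parameters and replace $Z$ by its truncation to finitely many modes. Both sides then equal $\log(\det(1+TZ)/\det(1+Z))$, since odd powers have zero trace. The truncations converge to $Z$ in $S_4$, and $N^{-1/2}\in S_{8/3}$. Hence the corresponding operators $\D^{-1}$ converge in trace norm, and we may pass to the limit. The identity extends to complex parameters by analyticity.

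The left side of \eqref{eq:det} is $-2\sum_n\frac{\nu\bar\zeta_n}{n(n+\nu)}+O(\kappa^2)$. Since $\bar\zeta_n=O(\kappa^2)$, this equals $-2\sum_{n\le\nu}\bar\zeta_n/n+O(\kappa^2)$, as required.
\end{proof}

In particular, $\K:\W\to\W_0$ is bounded. From now on all sequences are real. Let $\E$ be the space of sequences which are $O(n^{-2/3})$. For $e\in\E$, the tail $e\cdot1_{n>m}$ has norm $O(m^{-1/6}\|e\|_\E)$ in $\W_0$. So the inclusion $\E\subset\W_0$ is compact.

\begin{lemma}\label{lem:K}
The restriction of $\K:\W\to\W_0$ to sequences supported on the odd integers has a bounded right inverse. Moreover, $\K\mathbf 1\in\E$.
\end{lemma}

\begin{proof}
Let $\|v\|_{\W_0}\le1$. We first solve $\K y=v$ modulo $\E$, linearly in $v$.

\smallskip
\emph{Step 1: reduction to slowly varying data.} For $k=2l+1$, the kernel of $\K$ is
\[
\frac1{8(n-l-\frac12)}+\frac1n\,k_0\Big(\frac kn\Big),\qquad k_0(x)=\frac{2(x-1)_+}{x^3(2-x)}-\frac1{4(2-x)} .
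\]
The function $k_0$ is bounded and Lipschitz. The operator $\mathcal H$ on $\ell^2(\Z)$ with kernel $(n-l-\frac12)^{-1}$ is a Fourier multiplier of constant modulus $\pi$. In particular, $\mathcal H^{-1}=\pi^{-2}\mathcal H^*$.

Using a smooth partition of unity, write $v=\sum v_\lambda$ with $v_\lambda$ supported in $[\lambda/2,2\lambda]$. Choose a smooth $\chi$ supported in $[1/8,8]$ and equal to $1$ on $[1/4,4]$. Define $y_\lambda$ on odd integers by
\[
y_\lambda(2l+1)=8\chi(l/\lambda)(\mathcal H^{-1}v_\lambda)_l .
\]
The Fourier series of $v_\lambda$, and hence that of $\mathcal H^{-1}v_\lambda$, is bounded in $L^1$. So $y'=\sum y_\lambda$ is bounded in $\W$.

Let $\nabla$ denote the first difference. From the kernel of $\mathcal H^{-1}$ we see that $g=(1-\chi(\cdot/\lambda))\mathcal H^{-1}v_\lambda$ satisfies $\|\nabla^jg\|_{\ell^2}\lesssim\lambda^{1/2-j}$ for $j=0,1,2$. The same bounds hold for $\mathcal Hg$, so $\mathcal Hg=O(1)$ and $\nabla\mathcal Hg=O(1/\lambda)$. Consequently, for $n\asymp\lambda$, the sequence $v_\lambda-\K y_\lambda$ is $O(1)$ with differences $O(1/\lambda)$. It vanishes for $n>17\lambda$. For $n\le\lambda/16$ it is $O(n^2/\lambda^2)$ with differences $O(n/\lambda^2)$, directly from the definition of $\K$. Thus $f=v-\K y'$ is bounded in $\W_0$ and $\nabla f_n=O(1/n)$.

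\smallskip
\emph{Step 2: slowly varying data.} Let $F$ be the piecewise linear function with $F(\log n)=f_n$ which vanishes on $(-\infty,-1]$. It is bounded and Lipschitz, and it has a bounded primitive $F_1$ because $f\in\W_0$.

Let $Y\in C^{3/4}(\R)$, and put $y_k=Y(\log(k/2))$ for $k$ of one fixed parity and $y_k=0$ otherwise. Then $y\in\W$ by \eqref{eq:A}, and
\begin{equation}\label{eq:riem}
(\K y)_n=-\frac18\,\mathrm{p.v.}\!\int g(x)Y(x+\log n)\,dx+O(n^{-2/3}),\qquad g(x)=\frac{(2e^x-1)_+e^{-2x}}{e^x-1}.
\end{equation}
Indeed, the left side is a Riemann sum with step $2$ in the variable $k=2ne^x$. Subtract $Y(\log n)/(4(2n-k))$ from the summand for $|k-2n|<n$. This term cancels by symmetry in both the sum and the integral. What remains has oscillation $O(n^{-3/4}/(1+d))$ on a cell at distance $d\le n$ from $2n$. The other cells contribute an error $O(n^{-3/4})$ in total. This proves \eqref{eq:riem}.

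Let $m(\tau)=\mathrm{p.v.}\int g(x)e^{i\tau x}dx$. The substitution $\xi=e^{-x}/2$ gives
\[
m(0)=8\,\mathrm{p.v.}\!\int_0^1\frac{\xi(1-\xi)}{1-2\xi}\,d\xi=0,\qquad\text{while}\qquad m'(0)=i\int xg(x)\,dx\ne0 .
\]
In particular, \eqref{eq:riem} with $Y=1$ shows that $\K$ maps the indicators of the odd and of the even integers into $\E$. Hence $\K\mathbf 1\in\E$.

For $x>0$, the function $g(x)$ is positive and strictly decreasing. The function $-g(-x)=(2-e^x)_+e^{2x}/(e^x-1)$ is non-negative and non-increasing. Therefore
\[
\operatorname{Im}m(\tau)=\int_0^\infty(g(x)-g(-x))\sin\tau x\,dx\ne0\qquad(\tau\ne0).
\]
Next, $g(x)-e^{-x^2}/x$ is Lipschitz and decays exponentially together with its derivative. So $m(\tau)\to\pm i\pi$ as $\tau\to\pm\infty$, and $m'(\tau)=O(1/|\tau|)$. It follows that $m_1(\tau)=i\tau/((1+i\tau)m(\tau))$ is smooth and bounded, with $m_1'(\tau)=O(1/|\tau|)$. Its dyadic pieces have uniformly integrable Fourier transforms, so it is a bounded multiplier on $C^{3/4}(\R)$.

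Take $Y=-8\,m_1(-i\partial)(F_1+F)$. The main term in \eqref{eq:riem} is then $F(\log n)=f_n$. Together with Step 1, this gives a bounded operator $S$ from $\W_0$ to odd-supported sequences such that $\K S-1$ maps $\W_0$ boundedly into $\E$. The range of the restricted operator is therefore closed and of finite codimension.

\smallskip
\emph{Step 3: the cokernel is trivial.} Let a functional $\psi\in\W_0^*$ annihilate the range. Put $b_n=n\psi(1_{\{n\}})$ and $d_j=b_j-b_{j+1}$. By \eqref{eq:A}, $\sum_{j\asymp\lambda}|d_j|\lesssim\lambda^{3/2}$. Let
\[
c(n,l)=\frac{n(2l+1-n)_+}{2l+1-2n},\qquad C(j,l)=\sum_{1\le n\le j}c(n,l).
\]
The kernel of $\K$ at $k=2l+1$ is $-2nk^{-3}c(n,l)$. By antisymmetry under $n\mapsto2l+1-n$, we have $C(j,l)=0$ for $j\ge2l$, and $0\le C(j,l)\lesssim l^2\log2l$. The assumption on $\psi$ gives $\sum_nb_nc(n,l)=0$, that is, $\sum_jd_jC(j,l)=0$ for every $l\ge1$.

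Put $a_l=(2l+1)^{-11/2}$ and $B(j,l)=a_lC(j,l)+a_jC(l,j)$. Then $\sum_{j,l}B(j,l)d_jd_l=0$, and the series converges absolutely. For $1\le j\le l$ consider
\begin{align*}
\beta(j,l)&=B(j,l)-B(j-1,l)-B(j,l+1)+B(j-1,l+1)\\
&=\big[a_lc(j,l)-a_{l+1}c(j,l+1)\big]+\big[a_{j-1}c(l+1,j-1)-a_jc(l+1,j)\big].
\end{align*}
The first bracket is positive, because $a_l$ and $c(j,l)$ decrease in $l\ge j$. The second is non-negative, because $x^{-11/2}(x-1)_+/(2-x)$ is non-decreasing on $(0,2)$. Indeed,
\[
\frac{x}{(x-1)(2-x)}\ge3+2\sqrt2>\frac{11}2\qquad(1<x<2).
\]
Since $B(0,l)=0$ and $B(j,l)\to0$ as $l\to\infty$, we have $B(j,l)=\sum_{j'\le j,\ l'\ge l}\beta(j',l')$ for $j\le l$. Thus
\[
0=\sum_{j\le l}\beta(j,l)(d_j+\dots+d_l)^2 ,
\]
and $b_n$ is a constant $b$. Consequently $\psi(e)=b\sum e_n/n$ for $e\in\E$.

Apply this to $e=\K1_{\mathrm{odd}}$. Since $C(j,l)\ge j^2/2$ for $l\ge j$, the partial sums
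\[
\sum_{n\le j}e_n/n=-2\sum_l(2l+1)^{-3}C(j,l)
\]
are bounded above by a negative constant. Hence $b=0$, and $\psi$ vanishes on $\E$. Then $\psi=\psi\circ\K S=0$. The restricted operator is thus onto, and a finite rank correction of a parametrix gives a right inverse.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex}}\label{sec:flex}
The derivative of $\Psi(0,\cdot)$ at $\mathbf 1$ is $u\mapsto((u_{2n}),2\K u)$. By Lemma \ref{lem:K} it has a bounded right inverse $S$: choose the even terms first and the odd terms next. Apply the inverse function theorem with a parameter to $v\mapsto\Psi(\kappa,\mathbf 1+Sv)$. For all small $\kappa>0$, every real pair near $(\mathbf 1,\K\mathbf 1)$ is attained, by a real $u$ depending continuously on the pair.

We have $\sigma-n=\zeta+\zeta^2/(2n-\zeta)$. The correction is a Lipschitz map from a small ball of $\ell^\infty$ into $\ell^2$, and the same holds for the inverse substitution. Since $\K\mathbf 1\in\E$, the spectra so obtained fill a $\V$-neighbourhood of a sequence of the form $n\pm\gamma+O(n^{-2/3})$, where $\gamma=\kappa/2$. Deleting the error term for all large $n$ gives $G^\gamma$.

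It remains to find a domain. The operator $\D_\varphi$ corresponds to the Steklov problem on the unit disk with boundary density $\beta=(\varphi^{-1})'$, and $\log\beta$ is small in $C^{1/2}$. Let $f$ be holomorphic in the disk, with $f(0)=0$, $f'(0)>0$ and $\operatorname{Re}\log f'=\log\beta$ on the circle. By Privalov's theorem, $f'$ is close to $1$ in $C^{1/2}$. So $f$ is injective on the closed disk, and its image is the required domain. \qed

\smallskip
We also need the exterior version, in which harmonic functions are required to be bounded at infinity. For $m_a(z)=(z+a)/(1+\bar az)$, the density $\beta_a=(\beta\circ m_a)|m_a'|$ has the same spectrum as $\beta$. If $h$ is the harmonic extension of $\log\beta$, the first Fourier coefficient of $\log\beta_a$ is $(1-|a|^2)\partial h(a)-\bar a$. By the contraction principle it vanishes for a unique small $a$, depending continuously on $\beta$.

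Let $g$ be bounded and holomorphic in $|z|>1$, real at infinity, with $\operatorname{Re}g=\log\beta_a$ on the circle. Then $e^g$ has no residue. Its primitive is injective, since $e^g$ is close to $1$. Thus $G^\gamma+y$ is also the non-zero spectrum of the exterior of a $C^{1,1/2}$ Jordan curve of length $2\pi$. In both versions the curve stays $C^{1,1/2}$-close to the unit circle and depends continuously on $y$ in the $C^1$ topology.

\subsection{An identity between multisets}
We identify a locally finite multiset of positive numbers with its non-decreasing enumeration, and take unions with multiplicity. For $0<x<1$ put
\[
U(x)=\{|n+x|:n\in\Z\}.
\]
A multiset is \emph{regular} if it has no repeated elements and coincides, outside a bounded interval, with a finite union of rational dilates of such multisets. Its gaps are then bounded below.

A regular multiset is \emph{flexible} if it is a rational dilate of some $G^\gamma+y$, with $y$ in the open neighbourhood given by Theorem \ref{thm:flex}. A flexible multiset remains flexible when finitely many terms are moved slightly. The same is true when a tail of $rU(x)$ contained in it, with $r$ rational, is replaced by the corresponding tail of $rU(x')$ with $x'$ close to $x$. Indeed, this perturbation is a small multiple of an eventually periodic sequence of mean zero.

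\begin{lemma}\label{lem:identity}
Let $B,B'$ be flexible, let $x_0>0$, and suppose that $\{x_0\}\cup B\cup B'$ is regular. Then there are flexible multisets $G_0,\dots,G_k$ and $G_1',\dots,G_k'$ such that
\begin{equation}\label{eq:identity}
G_0\cup G_1\cup\dots\cup G_k=\{x_0\}\cup B\cup B'\cup G_1'\cup\dots\cup G_k',
\end{equation}
and this union is regular.
\end{lemma}

\begin{proof}
Write $X\sim Y$ if $X$ and $Y$ become equal after the same number of flexible multisets is added to each. This is an equivalence relation. It is compatible with unions, rational dilations and the removal of common elements. Any two flexible multisets are equivalent. If a flexible multiset remains flexible when a part $X$ of it is replaced by $Y$, then $X\sim Y$.

The first term of $G^\gamma$ can be moved within an open interval, and the rational dilates of this interval cover $(0,\infty)$. By connectedness, all one-element multisets are equivalent.

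Next we show that all the $U(x)$ are equivalent. It suffices to prove that $U(x')\sim U(x)$ for $x'$ near a given $x$. Suppose first that
\begin{equation}\label{eq:good}
0<\gamma:=\dist(qx,\Z)<\gamma_*\quad\text{for some integer }q\ge1 .
\end{equation}
Then $q^{-1}G^\gamma$ contains a tail of $U(x)$, which can be replaced by the tail of $U(x')$. The finitely many other terms can be moved one at a time.

Condition \eqref{eq:good} holds if $x$ is irrational, or if its reduced denominator exceeds $1/\gamma_*$. If $x$ has a smaller denominator $d\ge2$, take a large power $m$ of $d$ and use
\begin{equation}\label{eq:split}
U(x)=\bigcup_{j=0}^{m-1}m\,U\Big(\frac{x+j}m\Big).
\end{equation}
Each $(x+j)/m$ has reduced denominator $dm$, so the previous case applies.

By \eqref{eq:split} with $m=2$, we now have $\frac12U(\gamma)\sim U(\gamma)\cup U(\gamma)$. Since $U(\gamma)=\{\gamma\}\cup\{n\pm\gamma:n\ge1\}$, we also have $U(\gamma)\sim\{1\}\cup G^\gamma$. Cancelling one element, we get $\frac12G^\gamma\sim\{x_0\}\cup B\cup B'$. This is \eqref{eq:identity}.

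It remains to remove repetitions. For a suitable integer $m$, beyond a large multiple of $m$, every multiset in \eqref{eq:identity} is a union of tails of multisets $mU(x)$ with $0<x<1/2$. The same values of $x$ occur on the two sides, with the same multiplicities. Match these tails in pairs, and match the finitely many remaining terms in pairs as well. Keep fixed the pairs which involve $\{x_0\}\cup B\cup B'$. Move each other pair slightly, by the same amount on both sides. For generic displacements the union becomes regular.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
A \emph{cluster} is a finite union $K$ of disjoint closed Jordan domains, bounded by translates and dilates of the curves in the exterior version of Section \ref{sec:flex}. Let $E_K$ be the Dirichlet-to-Neumann form of its exterior, and let $\sigma(K)$ be the non-zero spectrum.

All families of clusters below are $C^1$-continuous in their parameters, so each eigenvalue is continuous. Within a family, the components have fixed perimeters, stay in a bounded set and stay a definite distance apart. One of them contains a fixed disk about the origin. By Schauder estimates, the Poisson kernels are uniformly of class $C^{1/2}$ for poles away from $K$. Hence the bounded harmonic extension $u_f$ of $f$ satisfies
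\begin{equation}\label{eq:poisson}
|u_f(z)|+|z|^2|\nabla u_f(z)|\lesssim\|f\|_{H^{-3/8}}\qquad\text{for large }|z|,
\end{equation}
uniformly in the family.

We call a regular multiset $X$ \emph{$k$-realisable} if there exist:
\begin{itemize}
\item a family of clusters $K_p$ with $k$ components, where $p$ ranges over a non-empty closed convex subset $\PP$ of a Banach space;
\item a closed ball $\mathcal B$ about $0$ in $\ell^2$, and a continuous map $\Theta:\PP\times\mathcal B\to\PP$;
\end{itemize}
such that $\Theta(\PP\times\mathcal C)$ is relatively compact for every compact $\mathcal C\subset\mathcal B$, and
\[
\Theta(p,e)=p\quad\Longrightarrow\quad\sigma(K_p)=X+e .
\]
By Section \ref{sec:flex}, a flexible multiset is $1$-realisable, with $\PP=\mathcal B$ and $\Theta(p,e)=e$.

\begin{lemma}\label{lem:merge}
Let $X$ be $k$-realisable and $X'$ be $k'$-realisable, and let $X\cup X'$ be regular. Then $\{x\}\cup X\cup X'$ is $(k+k')$-realisable for every sufficiently small $x>0$.
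\end{lemma}

\begin{lemma}\label{lem:close}
If some multiset is both $k$-realisable and $k'$-realisable, then there are Steklov isospectral bounded planar domains with $C^{1,1/2}$ boundaries which have $k$ and $k'$ holes.
\end{lemma}

Let us first deduce the theorem. Choose flexible $B,B'$ with regular union, by slightly moving finitely many terms of $G^\gamma$ and $G^{\gamma'}$ with $\gamma\ne\gamma'$. By Lemma \ref{lem:merge}, $\{x_0\}\cup B\cup B'$ is $2$-realisable for some $x_0$. Now apply Lemma \ref{lem:identity}. Starting from $G_0$ on the left and from $\{x_0\}\cup B\cup B'$ on the right, adjoin $G_j$ and $G_j'$ successively by Lemma \ref{lem:merge}. At each step use the same small number $x_j$ on both sides, smaller than all the other elements. We arrive at a multiset which is both $(k+1)$-realisable and $(k+2)$-realisable. Lemma \ref{lem:close} then gives Theorem \ref{thm:main}(ii).

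\begin{proof}[Proof of Lemma \ref{lem:merge}]
Consider $K=K_p\cup(K'_{p'}+R)$, where $R=e^{1/c}$ is large. We claim that
\[
|E_K(f,f')-E_{K_p}(f)-E_{K'_{p'}}(f')|\lesssim c\,\|(f,f')\|^2_{H^{-3/8}} .
\]
For the upper bound, cut off $u_f$ logarithmically between the radii $\sqrt R$ and $R/3$. Do the same for $u_{f'}$, and use \eqref{eq:poisson}. For the lower bound, write an arbitrary extension as $u_f+v$ in $\{|z|<R/3\}\setminus K_p$. The flux of $u_f$ through $|z|=R/3$ is zero, so the cross term in the Dirichlet integral is $O(R^{-1}\|f\|_{H^{-3/8}}\|\nabla v\|_{L^2})$. The integral over this region is therefore at least $E_{K_p}(f)-O(R^{-2}\|f\|^2_{H^{-3/8}})$. The same holds near the other cluster.

Let $e'(p,p',c)$ be the difference between $(\sigma_j(K))_{j\ge2}$ and the enumeration of $\sigma(K_p)\cup\sigma(K'_{p'})$. By Lemma \ref{lem:compare}, $|e'_j|\lesssim cj^{-3/4}$. So $e'$ is a continuous map into $\ell^2$, of norm $O(c)$, with relatively compact range.

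The same lemma gives $\sigma_1(K)\lesssim c$. Conversely, if a function has Dirichlet integral $1$, its means over fixed circles around the two clusters differ by $O(\sqrt{\log R})$. With the Poincar\'e inequality near each cluster, this gives $C^{-1}c\le\sigma_1(K)\le Cc$.

Let $c$ range over $[x/(2C),2Cx]$. Write a small perturbation of $\{x\}\cup X\cup X'$ as $(e_0,e)$, with $|e_0|\le x/2$. Split $e-e'$ into the subsequences $e^{(1)},e^{(2)}$ indexed by the elements of $X$ and of $X'$. Define the new map by
\[
(p,p',c)\longmapsto\Big(\Theta(p,e^{(1)}),\ \Theta'(p',e^{(2)}),\ \frac{c\,(x+e_0)}{\sigma_1(K)}\Big).
\]
For small $x$ it maps the parameter set into itself and has the required compactness property. At a fixed point $\sigma_1(K)=x+e_0$. Moreover, $\sigma(K_p)\cup\sigma(K'_{p'})=(X\cup X')+e-e'$ term by term, since $e-e'$ is smaller than half of every gap. Hence $(\sigma_j(K))_{j\ge2}=(X\cup X')+e$.
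\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:close}]
Let $X$ be the given multiset, and let $K_p$ be either of the two families. The length $\ell$ of $\partial K_p$ is the same for both, by Weyl's law \cite{Ag}. Fix $\gamma\in(0,\gamma_*)$. For $y$ in a small closed ball of $\ell^2$, let $\Omega_y$ be the domain with spectrum $G^\gamma+y$, and let $f_y$ be the conformal map onto it. Consider
\[
\Omega=\Omega_y\setminus(a+\eps K_p),\qquad a=f_y(r),\quad0\le r\le r_0<1,\qquad c=1/\log(1/\eps).
\]
We shall choose $r_0$ first and then take $\eps$ small. Write the Dirichlet-to-Neumann operator of $\Omega$ as $\left(\begin{smallmatrix}\D_0&B\\B^*&\D_1\end{smallmatrix}\right)$, where $\D_0$ acts on the outer curve and $\D_1$ on the boundaries of the holes. Let $h_0\le h_1\le\cdots$ be the eigenvalues of $\D_1$.

\smallskip
\emph{Step 1: the diagonal blocks.} Let $E_1$ be the form of $\D_1$, transplanted to $\partial K_p$. Extension by zero, and a logarithmic cut-off between the radii $\eps^{-1/4}$ and $\eps^{-1/2}$, give
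\[
0\le E_1(f)-E_{K_p}(f)\lesssim c\,\|f\|^2_{H^{-3/8}},
\]
with a constant independent of $r_0$. Therefore
\[
e'_j:=\eps h_j-\sigma_j(K_p)=O(cj^{-3/4})\quad(j\ge1),\qquad \eps h_0=E_1(1)/\ell+O(c^2).
\]
The number $E_1(1)$ is the capacity of the holes in $\Omega_y$. The holes lie between two disks about $a$ of radii $\asymp\eps$, and the conformal radius of $\Omega_y$ at $a$ is $\asymp1-r$. Comparison with level sets of the Green function gives $2\pi/E_1(1)=\log((1-r)/\eps)+O(1)$. Thus, for small $\eps$,
\begin{equation}\label{eq:h0}
\Big|\frac{2\pi}{\ell\eps h_0}-\log\frac{1-r}\eps\Big|\le C_0,
\end{equation}
where $C_0$ is independent of $r_0$ and serves for both families. Define $r_0$ by $\log(1-r_0)=-4C_0$. Choose an integer $h$ with $2\pi/(\ell\eps h)=\log(1/\eps)-2C_0+o(1)$. By \eqref{eq:h0},
\begin{equation}\label{eq:sign}
h_0<h-1\ \text{ if }r=0,\qquad h_0>h+1\ \text{ if }r=r_0 .
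\end{equation}
A logarithmic cut-off near $a$ shows in the same way that the forms of $\D_0$ and of $\Omega_y$ differ by $O(c\|f\|^2_{H^{-3/8}})$. Their spectra therefore differ by $O(c)$ in $\ell^2$.

\smallskip
\emph{Step 2: the coupling.} Let $e''$ be the difference between the non-zero spectrum of $\Omega$ and the enumeration of $(G^\gamma+y)\cup\{h_0,h_1,\dots\}$. We claim that $\|e''\|_{\ell^2}\lesssim\sqrt c$.

Let $\Gamma\subset\Omega_y$ be a circle about $a$ whose radius does not depend on $\eps$. By comparison with a logarithm, the Green function of $\Omega$ with pole on $\Gamma$ is $O(c)$ within distance $O(\eps)$ of $a$. So the Poisson kernel on the holes is $O(c/\eps)$. Hence the map sending data on the holes (and zero on the outer curve) to the values on $\Gamma$ has Hilbert--Schmidt norm $O(c\,\eps^{-1/2})$. The operator $B$ is this map followed by a bounded map $L^2(\Gamma)\to C^{1/2}(\partial\Omega_y)$.

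Let $m=h_0/2\asymp c/\eps$, and let $P$ be the spectral projection of $\D_0$ onto $[0,m]$. The conformal map $f_y$ and Step 1 give $\|\D_0g\|\lesssim\|g\|_{H^1}$. Mollifying $g$ at scale $1/m$, we deduce that $\|(1-P)g\|\lesssim m^{-1/2}\|g\|_{C^{1/2}}$. Thus
\[
\|(1-P)B\|^2_{\HS}+m^{-1}\|PB\|^2_{\HS}\lesssim\frac{c^2}{\eps m}\lesssim c .
\]
By the Hoffman--Wielandt inequality, applied to Rayleigh--Ritz approximations, deleting $(1-P)B$ changes the spectrum by $O(\sqrt c)$ in $\ell^2$.

The remaining term $PB$ couples $P\D_0\le m$ with $\D_1\ge2m$. By taking Schur complements, we see that the lower eigenvalues of this block lie between those of $P\D_0-m^{-1}PBB^*P$ and of $P\D_0$. The upper ones lie between those of $\D_1$ and of $\D_1+m^{-1}B^*PB$. The total displacement is thus at most $2m^{-1}\|PB\|_{\HS}^2\lesssim c$. Since sorting does not increase $\ell^2$ distances, the claim follows.

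For fixed $\eps$, Lemma \ref{lem:compare} also gives $e''_j=O(j^{-3/4})$, uniformly in $(y,p,r)$. Thus $e'$ and $e''$ are continuous maps into $\ell^2$ with relatively compact ranges.

\smallskip
\emph{Step 3: a fixed point.} The elements of $X$ lie in finitely many classes modulo $1$. By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large integers $1/\eps$ for which every element of $\eps^{-1}X$ is within $\gamma/2$ of an integer. For such $\eps$, the gaps of
\[
Y=G^\gamma\cup\{h\}\cup\eps^{-1}X
\]
are bounded below independently of $\eps$. Split $e''$ into the parts $e''_G,e''_h,e''_X$ indexed by the three parts of $Y$. Consider the map
\[
(y,p,r)\longmapsto\big(-e''_G,\ \Theta(p,-e'-\eps e''_X),\ [\,r+h-h_0-e''_h\,]\big),
\]
where $[\,\cdot\,]$ denotes the nearest point of $[0,r_0]$. For small $\eps$ this is a continuous self-map of a closed convex set with relatively compact range. By Schauder's theorem it has a fixed point.

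By \eqref{eq:sign}, the fixed point has $0<r<r_0$, and so $h_0=h-e''_h$. Moreover, $y=-e''_G$ and $(h_j)_{j\ge1}=\eps^{-1}X-e''_X$. Since $e''$ is small compared with the gaps of $Y$, the enumeration of $(G^\gamma+y)\cup\{h_0,h_1,\dots\}$ is $Y-e''$. By the definition of $e''$, the non-zero Steklov spectrum of $\Omega$ is exactly $Y$. We can use the same $\eps$ and $h$ for both families, so the two resulting domains are isospectral.
\end{proof}

\end{document}
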